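\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Plain}{\mathsf{Plain}}
\newcommand{\Active}{\mathsf{Active}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\title{Optimal Dynamic Mechanisms are not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller offers one item per day to a single buyer, whose private value follows a known Markov chain on finitely many values. Revenue-optimal contracts for such buyers are known in special cases, where a dynamic version of Myerson's virtual value theory applies. The general case has remained open.

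We show that it has no algorithmic solution. \emph{No algorithm can determine whether an optimal mechanism sells the item on the third day}, and no algorithm can decide whether the optimal revenue reaches a given rational number. There is also one fixed instance on which \emph{every} optimal mechanism is uncomputable. These results hold for every rational discount factor and a bounded number of values, even when the initial distribution is regular, the transitions are ordered by stochastic dominance, and every transition probability is within one percent of uniform.

The same construction applies to a finite horizon given in unary. There, computing the optimal revenue is PSPACE-hard.
\end{abstract}

\section{Introduction}\label{sec:intro}

Consider a seller who meets the same buyer every day, with one fresh item each time. The buyer privately learns his value each morning, and his values follow a Markov chain known to both parties. The seller commits to a long-term contract, and wants to maximize her expected discounted revenue. This is the basic problem of dynamic mechanism design, a subject that goes back to Baron and Besanko~\cite{BB84}.

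With one day, the solution is a posted price~\cite{Mye81}. With many days and independent values, the seller posts a price on the first day and sells all later items in advance. With persistent values, the standard method is the \emph{first-order approach}: keep only the local incentive constraints, derive a virtual value for every history of reports, allocate by virtual value, and then check the discarded constraints. This method solves many important cases~\cite{CL00,Bat05,KLN13,PST14}. But Battaglini and Lamba~\cite{BL19} show that the final check can fail quite generally, and no general method has replaced it.

One might still expect an algorithm to exist. There is one buyer, his type is one number, and the problem is a linear program whose constraints repeat every day. For a constant number of days, an optimal mechanism can be found in polynomial time~\cite{PPPR16}. We ask: \emph{can the optimal contract for a Markovian buyer be found in general, by any method?}\medskip

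\noindent\textbf{Selecting One Outcome.} An optimal contract is an infinite object, so we ask for only one bit of it. The following adapts a definition that Weinberg and Zhou~\cite{WZ20} gave for static auctions.

\begin{definition}[Select-Outcome Problem]
The input is an instance with rational data, and a history $h$ of reports. A solution is one of the two outcomes ``sell'' and ``keep'' that some revenue-optimal mechanism selects with positive probability on the last day of $h$.
\end{definition}

Call an instance \emph{well-behaved} if it has the following three properties.
\begin{itemize}
\item The first day's distribution has full support and increasing virtual values.
\item A higher value today makes tomorrow's value weakly higher, in the sense of first-order stochastic dominance.
\item If there are $N$ values, then every transition probability lies in $[0.99/N,\,1.01/N]$.
\end{itemize}

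\begin{theorem}[Main Result]\label{thm:main}
Fix any rational discount factor $\delta\in(0,1)$. No algorithm solves the Select-Outcome Problem, even for histories of length three. No algorithm decides whether the optimal revenue is at least a given rational number. Both statements hold for well-behaved instances whose number of values is bounded by an absolute constant.
\end{theorem}

Theorem~\ref{thm:main} leaves open that every instance has a simple optimal mechanism, which is merely impossible to find. Our second result rules this out.

\begin{theorem}\label{thm:fixed}
For every rational $\delta\in(0,1)$, there are a well-behaved instance with rational data and a constant $\varepsilon_0>0$ with the following property. For every optimal mechanism, no algorithm computes the allocation probability and the payment at a given history to within $\varepsilon_0$.
\end{theorem}

Optimal mechanisms always exist in our model (Lemma~\ref{lem:exist}), and they may be randomized. So the difficulty comes neither from an unattained supremum nor from an integrality constraint. All of our results concern \emph{exact} optimality, and do not preclude mechanisms with nearly optimal revenue.

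\subsection{Extension: Finite Horizons}
With $T$ days, the problem is a linear program of size exponential in $T$. We show that no polynomial-time method exists unless $\mathrm{P}=\mathrm{PSPACE}$.

\begin{theorem}\label{thm:finite}
Fix any rational $\delta\in(0,1]$. Given a well-behaved instance, a horizon $T$ in unary, and a rational number $B$, it is PSPACE-hard to decide whether the optimal revenue is at least $B$.
\end{theorem}

\subsection{Additional Implications for Dynamic Virtual Values}
In a single-item static auction, the right (ironed) virtual values essentially finish the job. Any consistent tie-breaking rule is optimal, and a formula gives the payments. It is natural to hope that the dynamic problem only lacks the right notion of ironing.

Our instances show that more is missing. In Theorem~\ref{thm:fixed}, optimal dual variables are explicit, and so are the resulting virtual values. They say to sell whenever the buyer's value is positive, with finitely many exceptions. What cannot be computed is a way to \emph{implement} this rule at the optimal revenue. In particular, no optimal mechanism for that instance is a finite automaton, or any computable recursion on promised utilities.

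\subsection{Very Brief Technical Overview}
Our starting point is the method of~\cite{WZ20}. They perturb nearly uniform distributions, so that a Myerson flow fixes most of the allocation and a hard problem governs the remaining close calls. Complementary slackness then lets them read the answer from one outcome of \emph{every} optimal mechanism. We use the same outline, with a flow that leaves exactly one tie among the histories that end in a positive value.

The new difficulty is that a finite Markov chain must impose infinitely many constraints on this tie. We arrange the types in palindromes. If the buyer's promised utilities have a matching symmetry, then the incentive constraints on the two sides of each palindrome are all tight. These equalities force the same symmetry on the next day. They also force any homogeneous linear equations we like between the promises made on consecutive days.

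\subsection{Related Work}
\noindent\textbf{Optimal Dynamic Contracts.} Courty and Li~\cite{CL00} study two periods, and Battaglini~\cite{Bat05} solves an infinite-horizon model with two Markovian types. Pavan, Segal and Toikka~\cite{PST14} develop the first-order approach in general. Battaglini and Lamba~\cite{BL19} study its failure with finitely many types, and propose approximately optimal contracts. The main models of~\cite{Bat05,BL19} have a divisible good with convex cost, whereas we use the linear model of auction theory. Fernandes and Phelan~\cite{FP00} give a recursive formulation for persistent types, whose state space is itself a fixed point. See~\cite{BV19} for a survey.\medskip

\noindent\textbf{Complexity of Dynamic Mechanism Design.} The closest work is by Papadimitriou, Pierrakos, Psomas and Rubinstein~\cite{PPPR16}. They prove NP-hardness for \emph{deterministic} two-day mechanisms under ex-post individual rationality, and give a linear program for randomized mechanisms. Approximation schemes are known for independent values under ex-post individual rationality~\cite{ADH16,MPTZ16}. Zhang and Conitzer~\cite{ZC21} prove hardness of approximation for long horizons in unstructured environments, which allow arbitrary preferences and controlled transitions. To our knowledge, no hardness result was known for randomized mechanisms that sell one item per day to a Markovian buyer.\medskip

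\noindent\textbf{Duality and Reductions in Mechanism Design.} We use the flows of Cai, Devanur and Weinberg~\cite{CDW16}, which Liu and Psomas~\cite{LP18} brought to dynamic auctions. Known lower bounds for static optimal mechanisms include \#P-hardness~\cite{DDT14,LLW26} and the communication bound of~\cite{WZ20}. Those problems are finite, and hence decidable.\medskip

\noindent\textbf{Undecidability for Markov Models.} Threshold problems are undecidable for probabilistic automata and partially observable decision processes~\cite{Paz71,MHC03}, and for the distance between hidden Markov models~\cite{Kie18}. In our problem nobody controls the chain, and its state is reported truthfully every day. Our encoding of polynomials by linear recurrences is a standard device from weighted automata~\cite{SS78}.

\subsection{Summary and Roadmap}
We embed any repeating system of linear constraints on a tree into the problem of selling to one Markovian buyer. Section~\ref{sec:prelim} defines the model and these systems, and Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:reduction} constructs the instance, Section~\ref{sec:flow} analyzes it, and Section~\ref{sec:conclusion} lists open questions. Appendix~\ref{app:prelim} proves the preliminary lemmas, and Appendix~\ref{app:finite} proves Theorem~\ref{thm:finite}.

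\section{Preliminaries}\label{sec:prelim}

\subsection{Selling to a Markovian Buyer}
\noindent\textbf{Setup and Notation.} There are $N=m+1$ \emph{types} $0,\dots,m$, with values $0\le v_0<\dots<v_m$. The first day's type is drawn from $f$. After type $s$, the next type is drawn from row $P_s$ of a stochastic matrix $P$. Both parties discount by $\delta$, the buyer is quasi-linear, and the seller has no cost.

A \emph{history} is a finite sequence of reports. We write $\emptyset$ for the empty history, and $hr$ for $h$ followed by $r$. The discounted probability of $h=(r_1,\dots,r_t)$ is $\pi(h):=\delta^{t-1}f_{r_1}P_{r_1r_2}\cdots P_{r_{t-1}r_t}$.\medskip

\noindent\textbf{Optimal Mechanisms.} A mechanism gives each nonempty history $h$ a probability of sale $x(h)\in[0,1]$ and an expected payment $p(h)$. We require $p$ to be bounded, by a constant that may depend on the mechanism.

Let $U_h(s)$ be the expected discounted utility of a buyer who has reported $h$, now has type $s$, and reports truthfully from now on. Let $W_{hr}(s)$ be his utility if he instead reports $r$ today. These are the unique bounded solution of
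\begin{equation}\label{eq:utility}
W_{hr}(s)=v_s\,x(hr)-p(hr)+\delta\sum_jP_{sj}U_{hr}(j),\qquad U_h(s)=W_{hs}(s).
\end{equation}
Write $S_h(s,r):=U_h(s)-W_{hr}(s)$ for the \emph{slack}. A mechanism is \emph{feasible} if $S_h(s,r)\ge0$ and $U_h(s)\ge0$ for all $h,s,r$. By the one-shot deviation principle, this says that the buyer gains neither by lying nor by leaving on any day. An \emph{optimal} mechanism maximizes $\Rev:=\sum_h\pi(h)p(h)$ among feasible mechanisms.

\begin{lemma}\label{lem:exist}
Every instance has an optimal mechanism.
\end{lemma}

\noindent\textbf{Edges and Slopes.} For $0\le k<m$, \emph{edge} $k$ joins types $k$ and $k+1$, and has length $d_k:=v_{k+1}-v_k$. Vectors below are indexed by edges, and $\one_k$ is the $k$th unit vector. Define
\begin{equation}\label{eq:M}
M_{kj}:=\delta\sum_{i>j}\big(P_{k+1,i}-P_{k,i}\big).
\end{equation}
The rows of $P$ are ordered by stochastic dominance exactly when $M\ge0$. Conversely, $P_0$ and $M$ determine $P$. In all of our instances, $M\ge0$ and the row sums of $M$ are at most $1/2$.

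Let $d^+$ be $d$ with its entry at edge $0$ replaced by zero, and let $g^\circ:=\sum_{t\ge0}M^td^+$. Define the \emph{excess} at $h$, and the \emph{slope} of report $r$ at $h$, by
\[
e_h(k):=U_h(k+1)-U_h(k)-g^\circ(k),\qquad \sigma_{hr}:=x(hr)\,d-d^++Me_{hr}.
\]
Intuitively, $g^\circ$ is the least information rent with which the seller can always serve all types except $0$. The excess measures rents against this baseline.

\begin{lemma}\label{lem:slopes}
Every mechanism satisfies
\begin{equation}\label{eq:slack}
S_h(s,r)=\sum_{k=r}^{s-1}(e_h-\sigma_{hr})(k)\ \text{ if } s>r,\qquad
S_h(s,r)=\sum_{k=s}^{r-1}(\sigma_{hr}-e_h)(k)\ \text{ if } s<r.
\end{equation}
Conversely, suppose that allocations $x(h)$ and a bounded family of vectors $e_h\ge-d^+$ make all these sums nonnegative. Then they are the allocations and excesses of a feasible mechanism with $U_\emptyset(0)=0$.
\end{lemma}

Call report $r$ \emph{safe} at $h$ if $\sigma_{hr}(k)\ge e_h(k)$ for all $k<r$, and $\sigma_{hr}(k)\le e_h(k)$ for all $k\ge r$. By~\eqref{eq:slack}, no type gains from a safe report.

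\subsection{Lagrangian Duality}
We specialize the flows of~\cite{CDW16} to our setting. Assume that $f$ and $P$ are positive, and let $\bar F_k:=\sum_{j>k}f_j$.

\begin{definition}[Flow and Virtual Values]\label{def:flow}
Give each history $hr$ a \emph{source} $t(hr)\in\{r,\dots,m\}$ and a multiplier $\lambda(hr)\ge0$, with finite total $\sum\lambda$. These form a \emph{flow} if, for all histories $h$, types $r$ and edges $j$,
\[
\sum_{i:\ i\le j<t(i)}\lambda(i)=\bar F_j,\qquad
\sum_{i:\ i\le j<t(hri)}\lambda(hri)=\lambda(hr)\sum_{k=r}^{t(hr)-1}M_{kj}.
\]
Let $H(hr):=\lambda(hr)/\pi(hr)$. The \emph{virtual value} of $hr$ is $\Phi(hr):=v_r-H(hr)\,(v_{t(hr)}-v_r)$.
\end{definition}

\begin{definition}[Witness]\label{def:witness}
A feasible mechanism is a \emph{witness} for a flow if:
\begin{itemize}
\item $U_\emptyset(0)=0$.
\item $S_h(t(hr),r)=0$ whenever $\lambda(hr)>0$.
\item $x(h)=1$ whenever $\Phi(h)>0$, and $x(h)=0$ whenever $\Phi(h)<0$.
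\end{itemize}
\end{definition}

\begin{lemma}\label{lem:duality}
Fix a flow, and let $B:=\sum_h\pi(h)\max\{\Phi(h),0\}$. Every feasible mechanism has $\Rev\le B$, with equality exactly when it is a witness.
\end{lemma}

So if one witness exists, then the optimal mechanisms are precisely the witnesses.

\subsection{Tree Systems}
\begin{definition}[Tree System]
A \emph{tree system} consists of rational $q\times n$ matrices $A_0,\dots,A_L$, a set $J\subseteq[n]$, and rational numbers $\bar z_i\in[0,1]$ for $i\in J$. A \emph{solution} gives each word $w\in[L]^*$ a vector $z_w\in\mathbb{R}^n_{\ge0}$, such that
\[
A_0z_w+\sum_{c=1}^LA_cz_{wc}=0\ \text{ for all } w,\qquad z_\emptyset(i)=\bar z_i\ \text{ for all } i\in J.
\]
It is a \emph{unit solution} if all its entries are at most $1$.
\end{definition}

Fix disjoint recursively enumerable sets $K_0,K_1\subseteq\mathbb{N}$ that are \emph{recursively inseparable}: no decidable set contains $K_1$ and avoids $K_0$. The usual example takes $K_i$ to be the set of programs that halt with output $i$.

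\begin{lemma}\label{lem:tree}
There are tree systems $\cS(a)$, computable from $a\in\mathbb{N}$ and differing only in the numbers $\bar z_i$, such that $1\notin J$ and:
\begin{itemize}
\item $\cS(a)$ has a unit solution. If $a\notin K_1$, it has one with $z_\emptyset(1)=0$.
\item If $a+j\in K_i$, where $j\ge0$ and $i\in\{0,1\}$, then every solution of $\cS(a)$ has $z_{w}(1)=i$ at the word $w=1^j$.
\end{itemize}
\end{lemma}

\section{Proof Overview}\label{sec:overview}
All three theorems use one reduction from tree systems.
\begin{enumerate}
\item[(i)] Section~\ref{sec:reduction} builds a well-behaved instance. Its low edges set up the first three days. Its high edges hold the data of the tree system.
\item[(ii)] Section~\ref{sec:theflow} modifies the canonical Myerson flow after the first-day report $2$.
\begin{itemize}
\item After this report, the virtual values say to withhold the second item from low types.
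\item One history $h^*$ of length three has virtual value exactly zero.
\end{itemize}
\item[(iii)] Section~\ref{sec:sound} shows that \emph{every witness solves the tree system}.
\begin{itemize}
\item Withholding the second item makes the report $2$ slightly attractive to type $1$. The seller must repair this with extra rents for high types on the second day.
\item The other first-day types restrict the shape of those rents. This shape reproduces itself along an infinite tree of histories.
\item Second differences of the rents on this tree form a solution, with $z_\emptyset(1)=1-x(h^*)$.
\end{itemize}
\item[(iv)] Section~\ref{sec:complete} shows that \emph{every unit solution gives a witness}. For the systems of Lemma~\ref{lem:tree}, step (iii) therefore applies to every optimal mechanism.
\end{enumerate}

\section{Our Reduction and its Properties}\label{sec:reduction}
Fix a tree system, and let $G:=2(q+|J|+2)+3$.\medskip

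\noindent\textbf{The edges.} Edges $3,\dots,G-1$ are the \emph{test edges}. Edges $G+2,\dots,m-1$ are the \emph{data edges}. In increasing order, the data edges form the consecutive blocks
\[
I,\quad C^0,\ \{o_0-1,o_0\},\ C^1,\quad R^1,\ \bar R^1,\ C^2,\quad R^2,\ \bar R^2,\ C^3,\quad\dots,\quad R^L,\ \bar R^L,\ C^{L+1}.
\]
\begin{itemize}
\item $I$ consists of $n+1$ edges $I_0<\dots<I_n$. It will store the current vector $z_w$.
\item $R^c$ consists of edges $R^c_0<\dots<R^c_n$. It will read the next day's vector $z_{wc}$. Its mirror image $\bar R^c$ consists of edges $\bar R^c_n<\dots<\bar R^c_0$. Let $o_c:=\bar R^c_n$, so that \emph{type} $o_c$ lies between the two blocks.
\item Each $C^c$ consists of $2q+4$ edges. These blocks will enforce the equations.
\end{itemize}
Define the \emph{windows} $\cW_0:=C^0\cup\{o_0-1,o_0\}\cup C^1$ and $\cW_c:=C^c\cup R^c\cup\bar R^c\cup C^{c+1}$ for $c\in[L]$. Window $\cW_c$ has the same number $\rho_c$ of edges on each side of type $o_c$. Consecutive windows share one block. By adding unused variables to the system, we may assume that $N\ge10G$.\medskip

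\noindent\textbf{The parameters.} Let $\mu:=\lceil N/\delta\rceil^{-c_0}$, where $c_0$ is a large absolute integer. The notation $O(\cdot)$ hides factors that are polynomial in $N/\delta$ and independent of $c_0$. Set $v_0:=0$ and
\[
d_k:=\begin{cases}1&\text{if $k=0$ or $k$ is a test edge},\\ \mu^{-4}&\text{if } k=G,\\ \mu^{-2}&\text{otherwise.}\end{cases}
\]
Also set
\[
\gamma:=\frac{\mu}{8n},\qquad \theta:=\frac{\mu^2}{2G},\qquad \tau:=\frac{2\delta^2\mu}{N^2},\qquad b_c:=\frac12+\frac{c}{4L}\quad(0\le c\le L).
\]
Let $n_C:=2+(L+2)(2q+4)$ count the edges $o_0-1,o_0$ and those of the $C$-blocks. Define $\kappa$ and $y^\flat$ by
\begin{equation}\label{eq:kappa}
\kappa=\mu(n+1)\Big(\frac14+2\sum_{c=1}^L\big(b_c+\tfrac{\mu}{4}\big)\Big)+\mu\, n_C\,\kappa,\qquad y^\flat:=\frac{\kappa}{\mu(n+1)(2L+1)}.
\end{equation}
Since $\mu$ is small and $b_c\le3/4$, we have $\gamma\le\kappa=O(\mu)$ and $0\le y^\flat\le1$.\medskip

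\noindent\textbf{The functionals.} For a vector $e$ and $i\in[n]$, let $\Delta_i(e):=e(I_i)-e(I_{i-1})$ and $\Delta^c_i(e):=e(R^c_i)-e(R^c_{i-1})$. Collect these in vectors $\Delta(e),\Delta^c(e)\in\mathbb{R}^n$. Define
\begin{align*}
\omega(e)&:=\sum_{k\ge G+2}e(k),\\
\nu(e)&:=\sum_{c=0}^L\sum_{t=1}^{\rho_c}\Big(\sum_{k=o_c}^{o_c+t-1}e(k)-\sum_{k=o_c-t}^{o_c-1}e(k)\Big),\\
\beta(e)&:=\nu(e)+\sum_{i=1}^n\Big(\Delta_i(e)+\sum_{c=1}^L\Delta^c_i(e)\Big).
\end{align*}
Note that $\nu(e)=0$ if $e$ is a palindrome on every window. Let $\ell_1(e),\dots,\ell_q(e)$ be the entries of
\[
\mu A_0\Delta(e)+\sum_{c=1}^LA_c\Delta^c(e),
\]
and let $\ell_0:=0$ and $\ell_{q+1}:=\nu$. All of these functionals depend only on the data edges. Fix a rational $\varepsilon\in(0,1/2]$, of polynomial bit length, so that all coefficients of $\varepsilon\beta$ and of each $\varepsilon\ell_j$ lie in $[-1/2,1/2]$.

Next, let
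\[
\chi(e):=-\frac{e(G)}{d_G},\qquad \xi(e):=-\frac{e(G+1)}{\tau d_1},\qquad \bar\omega:=\omega-\kappa\chi-\gamma\xi.
\]
Let $\psi_2:=0$, and let the \emph{tests} $\psi_3,\dots,\psi_{G-1}$ list the functionals
\begin{equation}\label{eq:tests}
\pm\ell_j\ \ (1\le j\le q+1),\qquad \pm(\Delta_i-\gamma\bar z_i\chi)\ \ (i\in J),\qquad \pm(\Delta_1-\gamma\xi).
\end{equation}

\noindent\textbf{The transitions.} Define the rows of $M$ by the following table. Let $P_0$ be uniform, and define the other rows of $P$ by~\eqref{eq:M}.
\begin{center}
\begin{tabular}{ll}
\toprule
Edge $k$ & $(Me)(k)$\\
\midrule
$0$ and $G$ & $0$\\
$1$ & $\mu\,\bar\omega(e)-d_1\chi(e)$\\
$2$ & $\theta\sum_{j=1}^Gj\,e(j)+\mu\,e(G+1)$\\
a test edge & $\mu\big(\bar\omega(e)+\varepsilon\psi_k(e)-\varepsilon\psi_{k-1}(e)\big)$\\
$G+1$ & $\tau\,e(1)$\\
\midrule
$I_i$ & $\mu\,e(0)$\\
$R^c_i$ and $\bar R^c_i$ & $\mu\big(e(0)+e(I_i)\big)$\\
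the $(j+1)$st edge from either end of $C^c$, for $0\le j\le q+1$ & $\mu\big(\omega(e)+\varepsilon\ell_j(e)\big)$\\
$o_0-1$ & $\mu\,\omega(e)$\\
$o_0$ & $\mu\big(\omega(e)+\varepsilon\beta(e)\big)$\\
\bottomrule
\end{tabular}
\end{center}
The rows in each window form a palindrome, except for the term $\varepsilon\beta$ at edge $o_0$.\medskip

\noindent\textbf{The initial distribution.} Choose $f$ so that $\bar F_k/f_k=H_k$ for all $k<m$, where
\[
H_0:=2,\qquad H_1:=2\mu^2,\qquad H_2:=\tfrac12N^2P_{2,G+1}P_{G+1,1},\qquad H_k:=\mu^5\quad(3\le k<m).
\]
That is, $f_k=\bar F_{k-1}/(1+H_k)$ for $k<m$ and $f_m=\bar F_{m-1}$, starting from $\bar F_{-1}=1$.

\begin{lemma}\label{lem:wellbehaved}
All entries of $M$ are nonnegative and $O(\mu)$. Moreover $P_{kj}=1/N+O(\mu)$, $H_2=1/2+O(\mu)$, and the instance is well-behaved.
\end{lemma}
\begin{proof}
In each row containing $\omega$ or $\bar\omega$, the coefficient of a data edge lies in $[0,2\mu]$, by the choice of $\varepsilon$. In a test row, the coefficients of $\chi$ and $\xi$ are at most $\mu(2\varepsilon\gamma-\kappa)\le0$ and $\mu(2\varepsilon\gamma-\gamma)\le0$. So the coefficients of $e(G)$ and $e(G+1)$ are nonnegative. All remaining entries are visibly nonnegative. Since $d_1/d_G=\mu^2$ and $1/(\tau d_1)=O(\mu)$, every entry is $O(\mu)$. The estimates on $P$ and $H_2$ follow, as does stochastic dominance.

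The first-day virtual values $v_k-H_kd_k$ of types $0,1,2$ are $-2$, $-1$ and $\mu^{-2}(1/2+O(\mu))$. For $k\ge3$ they lie in $[v_k-\mu,v_k]$, where $v_3>2\mu^{-2}$. So they are increasing.
\end{proof}

\section{Constructing a Flow and its Witnesses}\label{sec:flow}

\subsection{Modifying the Canonical Flow}\label{sec:theflow}
The canonical flow has $t(hr)=r+1$, and gives the first-order approach. We change it after the history $(2)$, where type $G+1$ becomes the source of all the reports $1,\dots,G$.

\begin{definition}[Modified Flow]
Histories ending in $m$ have source $m$ and multiplier $0$. For the others:
\begin{itemize}
\item Histories $(k)$ of length one have source $k+1$ and multiplier $\bar F_k$.
\item The histories $(2,j)$ with $1\le j\le G$ have source $G+1$ and multiplier $\theta\bar F_2$.
\item Every other history $hrj$ has source $j+1$ and multiplier $\lambda(hr)\sum_{k=r}^{t(hr)-1}M_{kj}$.
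\end{itemize}
\end{definition}

This is a flow. The only equations that do not hold by definition are those after $(2)$ at an edge $1\le j\le G$, and they read $j\theta\bar F_2=\bar F_2M_{2j}$. The total multiplier is finite because the row sums of $M$ are at most $1/2$. Let $h^*:=(2,G+1,1)$.

\begin{proposition}\label{prop:signs}
The modified flow has the following properties.
\begin{itemize}
\item $\Phi<0$ at the histories $(1),(2,1),\dots,(2,G)$, and $\Phi(h^*)=0$.
\item $\Phi>0$ at every other history that does not end in $0$.
\item If $h$ ends in $0$ then $\Phi(h)\le0$, strictly if $\lambda(h)>0$.
\item The bound $B$ of Lemma~\ref{lem:duality} is a rational number, computable from the instance.
\end{itemize}
\end{proposition}
\begin{proof}
The third bullet holds because $v_0=0$. Histories of length one were treated in Lemma~\ref{lem:wellbehaved}. For longer ones, note that $v_j/d_j\ge\mu^2$ for all $1\le j<m$. So a history that ends in $j\ge1$, has source $j+1$, and has $H=O(\mu^3)$ satisfies $\Phi>0$. Also, appending one report to a nonempty history multiplies $H$ by a factor that is $O(\mu)$, and hence at most $1$.

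This handles every history of length at least two that does not begin with $2$. Indeed, row $0$ of $M$ is zero, and $H_k=O(\mu^2)$ for $k\notin\{0,2\}$.

For $1\le j\le G$, the assumption $N\ge10G$ gives
\[
H(2,j)=\frac{H_2\,\theta}{\delta P_{2j}}=(1+O(\mu))\frac{N\mu^2}{4G\delta}\ge2.4\,\mu^2.
\]
Since $v_{G+1}-v_j\ge\mu^{-4}$ and $v_j\le2\mu^{-2}+G$, we get $\Phi(2,j)<0$. Proper extensions of $(2,j)$ have $H=O(\mu^3)$.

The only other report $j$ with $\lambda(2,j)>0$ is $G+1$. Here $H(2,G+1)=O(\mu)$ and $v_{G+1}>d_{G+1}$, so $\Phi(2,G+1)>0$. Its only one-report extension with a positive multiplier is $h^*$, and
\[
H(h^*)=\frac{H_2\,\mu\,\tau}{\delta^2P_{2,G+1}P_{G+1,1}}=\mu^2=\frac{v_1}{d_1}.
\]
So $\Phi(h^*)=0$, and proper extensions of $h^*$ have $H=O(\mu^3)$.

Finally, up to finitely many terms, $B$ is the sum of $\pi(hr)v_r-\lambda(hr)d_r$ over histories with $r\ge1$ (the second term is absent for $r=m$). Grouping by length gives two matrix geometric series, with ratios $\delta P$ and $M$. Both can be summed exactly.
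\end{proof}

\subsection{From Witnesses to Solutions}\label{sec:sound}
For a word $w=c_1\cdots c_t$, let $h(w):=(2,o_{c_1},\dots,o_{c_t})$. We write $e_2$ for the excess at $h(\emptyset)=(2)$.

\begin{theorem}\label{thm:sound}
For every witness, the vectors $z_w:=\Delta(e_{h(w)})/\gamma$ form a solution of the tree system. Moreover, $z_\emptyset(1)=1-x(h^*)$.
\end{theorem}

Fix a witness. The first day supplies the initial condition.

\begin{lemma}\label{lem:seed}
We have $\chi(e_2)=1$ and $\xi(e_2)=1-x(h^*)$. Every test in~\eqref{eq:tests} vanishes at $e_2$.
\end{lemma}
\begin{proof}
Let $\mathcal{E}:=\{(1),(2),(2,1),\dots,(2,G+1),h^*\}$. We first claim that $e_h(k)=0$ whenever $hk\notin\mathcal{E}$ and $\lambda(hk)>0$. For such a history, Proposition~\ref{prop:signs} gives $x(hk)d_k=d^+_k$, and $S_h(k+1,k)=0$. Hence
\[
e_h(k)=\sum_jM_{kj}\,e_{hk}(j).
\]
If $M_{kj}>0$, then $hkj$ is again outside $\mathcal{E}$ and has a positive multiplier. So the supremum of $|e_h(k)|$ over these histories is at most half of itself. It is finite, so it is zero.

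The claim gives $e_\emptyset(k)=0$ for $k\ge3$. Together with the tight constraints at $(1)$, $(2,G)$, $h^*$ and $(2,G+1)$, it also gives
\[
e_\emptyset(1)=-d_1,\quad e_2(G)=-d_G,\quad e_{(2,G+1)}(1)=-(1-x(h^*))\,d_1,\quad e_2(G+1)=\tau\,e_{(2,G+1)}(1).
\]
This determines $\chi(e_2)$ and $\xi(e_2)$.

Since $x(2)=1$, the slope of the first-day report $2$ equals $Me_2$ on all edges $k\ge1$. By~\eqref{eq:slack},
\[
0\le S_\emptyset(1,2)=(Me_2)(1)+d_1=\mu\,\bar\omega(e_2).
\]
We also know that $S_\emptyset(3,2)=0$. So for each test edge $k$,
\[
0\le S_\emptyset(k+1,2)=-\sum_{j=3}^k(Me_2)(j)=-\mu\big((k-2)\,\bar\omega(e_2)+\varepsilon\psi_k(e_2)\big).
\]
Thus $\psi_k(e_2)\le0$. The tests come in opposite pairs, so they all vanish.
\end{proof}

A \emph{data history} is the report $2$ followed by any number of reports that are at least $G+2$. If $h$ is a data history and $r\ge G+2$, then $x(hr)=1$ by Proposition~\ref{prop:signs}. Hence $\sigma_{hr}=Me_{hr}$ on the data edges.

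Now add the slacks of types $o_c+t$ and $o_c-t$ for the report $o_c$, using~\eqref{eq:slack}. Mirror rows of $M$ cancel, except for the term $\varepsilon\beta$ when $c=0$. Summing over $c$ and $t$ gives, for every data history $h$,
\begin{equation}\label{eq:key}
\nu(e_h)=\sum_{c=0}^L\sum_{t=1}^{\rho_c}\big(S_h(o_c+t,o_c)+S_h(o_c-t,o_c)\big)+\rho_0\mu\varepsilon\,\beta(e_{ho_0}).
\end{equation}

\begin{lemma}\label{lem:nonneg}
For every data history $h$, all of $\Delta_i$, $\Delta_i^c$, $\nu$ and $\beta$ are nonnegative at $e_h$.
\end{lemma}
\begin{proof}
Let $k-1$ and $k$ be data edges. Adding $S_h(k+1,k)\ge0$ and $S_h(k-1,k)\ge0$ gives
\[
e_h(k)-e_h(k-1)\ge(Me_{hk})(k)-(Me_{hk})(k-1).
\]
With $k=I_i$, this shows that $\Delta_i(e_h)\ge0$ for all data histories. With $k=R^c_i$, it then shows that $\Delta^c_i(e_h)\ge\mu\Delta_i(e_{hk})\ge0$.

Hence $\beta\ge\nu$ at all data histories, and~\eqref{eq:key} gives $\nu(e_h)\ge\rho_0\mu\varepsilon\,\nu(e_{ho_0})$. The excesses are bounded and $\rho_0\mu\varepsilon<1$, so iterating gives $\nu(e_h)\ge0$.
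\end{proof}

The next lemma is the core of the reduction. The single equation $\nu=0$ reproduces itself on the next day, and brings all equations of the tree system with it.

\begin{lemma}\label{lem:propagate}
Let $h$ be a data history with $\nu(e_h)=0$. Then for every $c\in[L]$:
\begin{itemize}
\item $\ell_j(e_{ho_c})=0$ for all $j\le q+1$. In particular, $\nu(e_{ho_c})=0$.
\item $\Delta^c(e_h)=\mu\,\Delta(e_{ho_c})$.
\end{itemize}
\end{lemma}
\begin{proof}
Every term on the right of~\eqref{eq:key} is nonnegative, so every term is zero. The slacks are partial sums of $\pm(e_h-Me_{ho_c})$, taken outward from $o_c$. Therefore
\begin{equation}\label{eq:window}
e_h=Me_{ho_c}\ \text{ on }\cW_c,\qquad\text{for } 0\le c\le L.
\end{equation}
Restricting~\eqref{eq:window} to $R^c$ proves the second bullet.

Next, $\beta(e_{ho_0})=0$. By Lemma~\ref{lem:nonneg} its summands are nonnegative, so $\nu$, $\Delta$ and all $\Delta^c$ vanish at $e_{ho_0}$. Hence every $\ell_j$ vanishes there.

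The block $C^c$ lies in both $\cW_{c-1}$ and $\cW_c$, so~\eqref{eq:window} gives $Me_{ho_{c-1}}=Me_{ho_c}$ on $C^c$. The first edge of the block shows that $\omega$ agrees at these two vectors. The other edges then show that every $\ell_j$ agrees. The first bullet follows by induction on $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sound}]
By Lemma~\ref{lem:seed}, all $\ell_j$ vanish at $e_2$. By Lemma~\ref{lem:propagate} and induction, they vanish at every $e_{h(w)}$, and $\Delta^c(e_{h(w)})=\mu\gamma z_{wc}$. The equations $\ell_1=\dots=\ell_q=0$ at $e_{h(w)}$ now read
\[
\mu\gamma\Big(A_0z_w+\sum_cA_cz_{wc}\Big)=0.
\]
Lemma~\ref{lem:nonneg} gives $z_w\ge0$. The remaining tests in Lemma~\ref{lem:seed} give $z_\emptyset(i)=\bar z_i$ for $i\in J$, and $z_\emptyset(1)=1-x(h^*)$.
\end{proof}

\subsection{From Solutions to Witnesses}\label{sec:complete}

\begin{theorem}\label{thm:complete}
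If the tree system has a unit solution, then the modified flow has a witness.
\end{theorem}
\begin{proof}
Fix a unit solution $z$, and let $\zeta:=z_\emptyset(1)$.\medskip

\noindent\textbf{Encoding the solution.} Let $\eta_w:=1/4$ for nonempty $w$, and $\eta_\emptyset:=1/4+\gamma\zeta/(\mu(n+1))$. Let $y_0(w),\dots,y_n(w)$ be the numbers with mean $\eta_w$ and increments
\[
y_i(w)-y_{i-1}(w)=z_w(i)/(8n).
\]
They are nondecreasing and within $1/8$ of their mean. Since $\eta_w\in[1/8,3/8]$, they lie in $[0,1/2]$. Define a nonnegative vector $a_w$, supported on the data edges, by
\[
a_w(I_i):=\mu\,y_i(w),\qquad a_w(R^c_i)=a_w(\bar R^c_i):=\mu\big(b_c+\mu\,y_i(wc)\big),
\]
and $a_w(k):=\mu\kappa$ on the other $n_C$ data edges.

This vector is a palindrome on every window. It has $\Delta(a_w)=\gamma z_w$ and $\Delta^c(a_w)=\mu\gamma z_{wc}$. So every $\ell_j(a_w)$ is zero, and $\beta(a_w)\ge0$. Also,
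\begin{equation}\label{eq:omega}
\omega(a_w)=\mu(n+1)\Big(\eta_w+2\sum_{c=1}^L(b_c+\mu\eta_{wc})\Big)+\mu\,n_C\,\kappa.
\end{equation}
By~\eqref{eq:kappa}, this is $\kappa$ for nonempty $w$, and $\kappa+\gamma\zeta$ for $w=\emptyset$.

We give each history $h$ a \emph{plan}. It specifies $e_h$ and, for each report $r$, the allocation $x(hr)$ and the plan of $hr$. By default, report $0$ has $x=0$, all other reports have $x=1$, and the next plan is $\Plain(0,0)$, which has excess zero. A report with $x=0$ and next excess zero has slope $-d^+$. A report with $x=1$ and next excess $e'$ has slope $\one_0+Me'$. All our excesses are at least $-d^+$, so report $0$ is always safe.\medskip

\noindent\textbf{Plain plans.} For $y,y'\in[0,1]$, the plan $\Plain(y,y')$ has excess $y\one_0+y'M\one_0$. Every report $r\ge1$ leads to $\Plain(y',0)$. Its slope is $1\ge y$ on edge $0$, and equals the excess on all other edges. So all reports are safe.

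The vector $M\one_0$ equals $\mu$ on the blocks $I,R^c,\bar R^c$, and is zero elsewhere. So at the excess of $\Plain(y,y^\flat)$ we have $\omega=\kappa$, while $\beta$ and all $\ell_j$ vanish.\medskip

\noindent\textbf{Active plans.} For nonempty $w$ and $y\in[0,1]$, the plan $\Active(w,y)$ has excess $y\one_0+a_w$. Reports $r\le G+1$ are treated by default. A report $r\ge G+2$ has $x=1$, and its next plan depends on the block containing edge $r$. Report $m$ is treated like $m-1$. The table gives the next plans, and the resulting slopes on the data edges.
\begin{center}\small
\begin{tabular}{lllll}
\toprule
Report & Next plan & On $I$ & On $R^{c'}_i$ and $\bar R^{c'}_i$ & On other data edges\\
\midrule
$I_j$ & $\Plain(y_j(w),0)$ & $\mu y_j(w)$ & $\mu y_j(w)$ & $0$\\
in $\cW_0$ & $\Plain(b_0,y^\flat)$ & $\mu b_0$ & $\mu(b_0+\mu y^\flat)$ & $\mu\kappa$\\
in $R^c\cup\bar R^c\cup C^{c+1}$ & $\Active(wc,b_c)$ & $\mu b_c$ & $\mu(b_c+\mu y_i(wc))$ & $\mu\kappa$ ($\ge\mu\kappa$ on $o_0$)\\
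\bottomrule
\end{tabular}
\end{center}
On each data edge $k$, the slope of report $k$ equals $a_w(k)$. On each data edge other than $o_0$, the slope is nondecreasing in the report, because $y_j(w)\le b_0$ and $b_c-b_{c-1}\ge\mu$. On edge $o_0$, lower reports have slope at most $\mu\kappa$, and higher reports have slope at least $\mu\kappa$.

Reports $1,\dots,G+1$ have slope zero on all edges $k\ge1$. On edges $1,\dots,G+1$, the excess is zero and higher reports have nonnegative slope. On edge $0$, every report $r\ge1$ has slope $1\ge y$. So all reports are safe.\medskip

\noindent\textbf{The history $(2,G+1)$.} The excess is $-\zeta d_1\one_1$. Set $x(h^*):=1-\zeta$, and use the defaults otherwise. Report $1$ has slope $1-\zeta$ on edge $0$ and $-\zeta d_k$ on each edge $k\ge1$. Higher reports have slope $\one_0$. So all reports are safe.\medskip

\noindent\textbf{The history $(2)$.} The excess is
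\[
e_2:=a_\emptyset-\sum_{k=1}^Gd_k\one_k-\zeta\tau d_1\one_{G+1}.
\]
Reports $0,\dots,G$ have $x=0$ and lead to $\Plain(0,0)$. Their slope $-d^+$ equals $e_2$ on edges $0,\dots,G$, and is at most $e_2$ on higher edges.

Report $G+1$ has $x=1$ and leads to the plan above. Its slope is $\one_0-\zeta d_1(\theta\one_2+\tau\one_{G+1})$. This is at least $e_2$ on edges $k\le G$, equal to it on edge $G+1$, and at most $e_2$ on the data edges.

Reports $r\ge G+2$ follow the table with $w=\emptyset$. The data edges are checked as before. On the lower edges, their slopes are nonnegative while $e_2\le0$. So all reports are safe.\medskip

\noindent\textbf{The empty history.} Reports $0$ and $1$ have $x=0$, and report $2$ leads to the plan above. Everything else is by default. The excess is $e_\emptyset:=-d_1\one_1+(Me_2)(2)\,\one_2$, where
\[
(Me_2)(2)=-\theta\sum_{k=1}^Gk\,d_k-\mu\zeta\tau d_1=-\tfrac12\mu^{-2}+O(1)\in[-d_2,0].
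\]
Reports $0$ and $1$ have slope $-d^+$, and reports $r\ge3$ have slope $\one_0$. These are safe.

For report $2$ we check~\eqref{eq:slack} directly. We have $\chi(e_2)=1$, $\xi(e_2)=\zeta$ and $\bar\omega(e_2)=0$, and all tests vanish at $e_2$. So the slope of report $2$ exceeds $e_\emptyset$ on edge $0$, and equals $e_\emptyset$ on edges $1,\dots,G$. On edge $G+1$ it is smaller than $e_\emptyset$ by $\tau d_1\ge1$. On the data edges, the absolute differences sum to $O(\mu)<1$. So all slacks are nonnegative.\medskip

\noindent\textbf{The witness conditions.} Lemma~\ref{lem:slopes} now gives a feasible mechanism with $U_\emptyset(0)=0$. Its allocations agree with the signs in Proposition~\ref{prop:signs}.

Every history that begins with $(2,r)$, for $r\ge G+2$, has multiplier zero. So a constraint with a positive multiplier occurs only at $\emptyset$, at $(2)$, at $(2,G+1)$, or at a history with plan $\Plain(0,0)$. At each of these, $\sigma_{hr}(r)=e_h(r)$ for all $r<m$, so $S_h(r+1,r)=0$. At $(2)$, we also saw that the slope of each report $j\le G$ equals $e_2$ on edges $j,\dots,G$, so $S_{(2)}(G+1,j)=0$. The mechanism is therefore a witness.
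\end{proof}

We can now prove both infinite-horizon results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the reduction to the system $\cS(a)$ of Lemma~\ref{lem:tree}. The number of types does not depend on $a$ or $\delta$. The system has a unit solution, so by Theorem~\ref{thm:complete} and Lemma~\ref{lem:duality}, every optimal mechanism is a witness.

By Theorem~\ref{thm:sound}, every optimal mechanism has $x(h^*)=0$ if $a\in K_1$, and $x(h^*)=1$ if $a\in K_0$. An algorithm for the Select-Outcome Problem would therefore separate $K_1$ from $K_0$, which is impossible.

For the revenue, add the initial condition $z_\emptyset(1)=0$ to $\cS(a)$, and compute the instance and its bound $B$. If $a\notin K_1$, there is a unit solution, and the optimal revenue is $B$. If $a\in K_1$, there is no solution and hence no witness. By Lemmas~\ref{lem:exist} and~\ref{lem:duality}, the optimal revenue is then less than $B$. Since $K_1$ is undecidable, the theorem follows.
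\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Apply the reduction to $\cS(0)$. Suppose that an algorithm computes $x$ and $p$ for some optimal mechanism to within $\varepsilon_0$. The mechanism has a bound on its payments, which we may build into the algorithm. Unrolling~\eqref{eq:utility} for enough days then computes any $U_h(s)$ to within
\[
\varepsilon_1:=\varepsilon_0\Big(1+\frac{v_m+1}{1-\delta}\Big).
\]
The number $z_w(1)$ of Theorem~\ref{thm:sound} is a second difference of $U_{h(w)}$, minus a known constant, divided by $\gamma$. So we can compute it to within $4\varepsilon_1/\gamma$. This is less than $1/2$ for a suitable $\varepsilon_0$ that depends only on the instance. Rounding the estimate at $w=1^j$ then separates $j\in K_1$ from $j\in K_0$, a contradiction.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
Selling one item per day to one Markovian buyer has no exact algorithmic solution, even under regularity and stochastic dominance. The obstruction remains after the right virtual values have been found. It lies in breaking a tie and in setting payments. Several questions remain.
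\begin{itemize}
\item How many values are needed? Our bound is constant but large. Is the problem decidable with three values?
\item Can nearly optimal mechanisms be found in time polynomial in the number of values, the horizon and the inverse error? The revenue differences in our reduction are too small to rule this out.
\item Do similar results hold with a strictly convex cost, as in~\cite{BL19}, or with ex-post individual rationality, as in~\cite{PPPR16}? Our witnesses rely on pooling many types at the same allocation, and on charging for future rents in advance.
\end{itemize}

\appendix
\section{Omitted Proofs from Section~\ref{sec:prelim}}\label{app:prelim}
We use one observation repeatedly. Given allocations $x$ and any bounded family $U$, Equation~\eqref{eq:utility} with $s=r$ defines bounded payments for which $U$ is the buyer's utility. So we may identify mechanisms with pairs $(x,U)$. In these terms,
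\begin{equation}\label{eq:revenue}
\Rev=\sum_{h,r}\pi(hr)\,v_r\,x(hr)-\sum_sf_sU_\emptyset(s).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:exist}]
For a feasible mechanism, let $D$ be the supremum of $U_h(s)-U_h(r)$ over all $h,s,r$. We have
\[
U_h(s)-U_h(r)\le W_{hs}(s)-W_{hs}(r)\le v_m+\delta D,
\]
so $D\le v_m/(1-\delta)$. Subtracting $\min_sU_h(s)$ from each $U_h$ preserves all slacks, and does not decrease the revenue. So we may restrict to $0\le U\le v_m/(1-\delta)$. The feasible pairs $(x,U)$ in this range form a nonempty compact set in the product topology, on which~\eqref{eq:revenue} is continuous.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slopes}]
Let $g_h:=g^\circ+e_h$ be the vector of increments of $U_h$. Summation by parts in~\eqref{eq:utility} gives
\[
W_{hr}(k+1)-W_{hr}(k)=x(hr)\,d_k+(Mg_{hr})(k)=g^\circ(k)+\sigma_{hr}(k),
\]
where we used $g^\circ=d^++Mg^\circ$. Since $U_h(r)=W_{hr}(r)$, summing increments from $r$ to $s$ proves~\eqref{eq:slack}.

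Conversely, define $U_h(s):=\sum_{k<s}(g^\circ+e_h)(k)$. This family is bounded, and it is nonnegative because $g^\circ\ge d^+$. By~\eqref{eq:slack}, the mechanism $(x,U)$ is feasible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:duality}]
With $t=t(hr)$, the previous proof shows that
\[
S_h(t,r)=\sum_{k=r}^{t-1}\big(g_h-Mg_{hr}\big)(k)-x(hr)\,(v_t-v_r).
\]
Multiply by $\lambda(hr)$ and sum over all histories. The series converges absolutely. By Definition~\ref{def:flow}, the terms in $g_h$ cancel for every nonempty $h$. The terms in $g_\emptyset$ sum to $\sum_k\bar F_kg_\emptyset(k)=\sum_sf_sU_\emptyset(s)-U_\emptyset(0)$. Substituting into~\eqref{eq:revenue} gives
\[
\Rev=\sum_h\pi(h)\Phi(h)x(h)-U_\emptyset(0)-\sum_{h,r}\lambda(hr)\,S_h(t(hr),r).
\]
Both claims follow.
\end{proof}

In a tree system we may also use homogeneous inequalities. Replace an inequality $E\ge0$ by the equation $E=\Lambda z'_w$, where $z'$ is a new variable and $\Lambda$ is the sum of the absolute coefficients of $E$. This preserves both solutions and unit solutions.

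\begin{proof}[Proof of Lemma~\ref{lem:tree}]
By the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Mat93}, every recursively enumerable set is Diophantine. So for some $L$ there are integer polynomials $p_0,p_1$ such that $t_1\in K_i$ exactly when $p_i(t_1,\dots,t_{L-1})=0$ for some $t_2,\dots,t_{L-1}\in\mathbb{N}$. Define
\[
Q_i(t):=1-p_i(t_1,\dots,t_{L-1})^2-(t_L-t_1)^2.
\]
On $\mathbb{N}^L$, this is $1$ if $p_i=0$ and $t_L=t_1$, and is at most $0$ otherwise. Let $D$ bound the degrees of $Q_0$ and $Q_1$, and let $\rho:=2^{-D}$.

For a word $w$, let $t=t(w)$ count the occurrences of each letter, with $a$ added to $t_1$. Write $|t|:=\sum_ct_c$. The system has the following variables.
\begin{itemize}
\item For each monomial $t^\alpha$ of degree at most $D$, a variable forced to equal $\rho^{|t|}t^\alpha\in[0,1]$. By the binomial theorem, the values at $wc$ are fixed linear combinations of the values at $w$. We impose these equations, and the correct initial values. Only the initial values depend on $a$.
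\item A variable $u$ with $u_\emptyset=1$ and $u_{wc}=u_w$.
\item A variable $F$ with $F_\emptyset=1$, $F_{w1}=u_w$, $F_{wc}=\rho F_w$ for $1<c<L$, and $F_{wL}=\rho^2F_w$.
\item A variable $Y$, listed first, with $Y_{wc}=\rho Y_w$ for $1<c<L$ and $Y_{wL}=\rho^2Y_w$. It has no initial value and no equation for the letter $1$.
\end{itemize}
We add three inequalities, whose right sides are linear in these variables:
\[
F_w\ge Y_w,\qquad Y_w\ge\rho^{|t|}Q_1(t),\qquad F_w-Y_w\ge\rho^{|t|}Q_0(t).
\]

For the first bullet, set $Y_w:=F_w$ if $t_1\in K_1$, and $Y_w:=0$ otherwise. The inequality involving $Q_i$ is nontrivial only when $Q_i(t)=1$. In that case $t_1\in K_i$ and $t_L=t_1$, so its left side is
\[
F_w\ge\rho^{t_2+\dots+t_{L-1}+2t_L}=\rho^{|t|}.
\]

For the second bullet, suppose that $a+j\in K_i$. Extend $1^j$ by letters other than $1$ to a word $w$ with $Q_i(t)=1$. In any solution, $F_w=\rho^{|t|}$, $Y_w=\rho^{|t|}Y_{1^j}$, and $0\le Y_{1^j}\le1$. The inequality involving $Q_i$ at $w$ forces $Y_{1^j}=i$.
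\end{proof}

\section{Finite Horizons}\label{app:finite}
With horizon $T$, only histories of length at most $T$ have allocations and payments, and $U_h=0$ when $|h|=T$. We use the instance of Section~\ref{sec:reduction}, whose construction also allows $\delta=1$. Let $B_T$ be the sum defining $B$, restricted to histories of length at most $T$.

\begin{proposition}\label{prop:finite}
Let $D\ge1$ and $T:=D+3$. If the tree system has a unit solution with $z_w=0$ for all $|w|\ge D$, then the optimal $T$-day revenue is $B_T$. If it has no solution, then the optimal $T$-day revenue is less than $B_T$.
\end{proposition}
\begin{proof}
In the definition of $e_h$, replace $g^\circ$ by $\sum_{t<T-|h|}M^td^+$. Then $e_h=0$ for $|h|=T$, and we set $e_h:=0$ for longer histories too. The proofs of Lemmas~\ref{lem:slopes} and~\ref{lem:duality} apply for $|h|<T$, with the flow truncated at length $T$.

For a witness, the proof of Lemma~\ref{lem:seed} is unchanged. The rest of Section~\ref{sec:sound} uses only that, at data histories, the sums in~\eqref{eq:slack} over data edges are nonnegative with $\sigma_{hr}=Me_{hr}$. This holds trivially for $|h|\ge T$. So every witness still gives a solution. The optimum of a finite linear program is attained, and the second claim follows.

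For the first claim, we stop the construction of Theorem~\ref{thm:complete} at depth $D$. For $|w|=D$, replace $\Active(w,y)$ by $\Plain(y,y^\flat)$, and set $y_i(w):=y^\flat$ and $\eta_w:=y^\flat$. This excess has $\omega=\kappa$, $\beta=0$ and all $\ell_j=0$, and it equals $\mu y_i(w)$ on $I_i$. The increments of $y_i(w)$ are zero, in agreement with $z_w=0$. So the table of slopes at its parent remains valid.

For $|w|<D$, define backwards
\[
\eta_w:=\frac14+2\mu\sum_{c=1}^L\Big(\frac14-\eta_{wc}\Big),
\]
adding $\gamma\zeta/(\mu(n+1))\le1/16$ when $w=\emptyset$. Since $2L\mu\le1/16$, these numbers lie in $[1/8,3/8]$. By~\eqref{eq:omega}, each $\omega(a_w)$ has the same value as before, so the verification is unchanged.

Every history of length $D+2$ now has a plan $\Plain(y,0)$. So every history of length $T$ has excess zero, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
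We reduce from Stochastic Satisfiability, which is PSPACE-complete~\cite{Pap85}. The input is a CNF formula on $k$ Boolean variables, which are set in order, alternately by a player and by a fair coin. The question is whether the player can satisfy the formula with probability greater than $1/2$.

Use two letters, one for each truth value. For each level $0\le t\le k$, introduce variables $u^t$ and $Y^t$, and a variable $X^{t,j}$ for each clause $j$. Initially $u^0=X^{0,j}=1$ and $Y^0=1/2$. For $t<k$ and each letter $c$, impose:
\begin{itemize}
\item $u^{t+1}_{wc}=u^t_w$.
\item $X^{t+1,j}_{wc}=0$ if giving Boolean variable $t+1$ the value $c$ satisfies clause $j$, and $X^{t+1,j}_{wc}=X^{t,j}_w$ otherwise.
\item $Y^t_w\ge Y^{t+1}_{wc}$ if the player sets Boolean variable $t+1$, and $2Y^t_w\ge Y^{t+1}_{w1}+Y^{t+1}_{w2}$ if the coin does.
\end{itemize}
Finally, impose $Y^k_w\ge u^k_w-\sum_jX^{k,j}_w$.

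In any solution, backward induction shows that $Y^{|w|}_w$ is at least the player's optimal winning probability after the partial assignment $w$. So there is no solution if the initial probability exceeds $1/2$.

Otherwise, let $Y^{|w|}_w$ equal this probability for $1\le|w|\le k$. Give the other variables of level $|w|$ their forced values, and set all variables of other levels to zero. This is a unit solution that vanishes for $|w|\ge k+1$.

Apply Proposition~\ref{prop:finite} with $D=k+1$. The optimal revenue is at least $B_T$ exactly when the formula is a no-instance. The instance has polynomial bit length, and $B_T$ can be computed in polynomial time from powers of $\delta P$ and $M$, as in Proposition~\ref{prop:signs}. Since PSPACE is closed under complement, the theorem follows.
\end{proof}

\end{document}
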